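\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\Pp}{\mathbb P}
\newcommand{\cB}{\mathcal B}\newcommand{\cW}{\mathcal W}\newcommand{\cG}{\mathcal G}
\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Dyson's spike in higher dimensions:\\ random hopping on Poisson points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study a random hopping operator between two Poisson processes in $\R^d$, with rapidly decaying Gaussian edge weights, and its expected spectral measure $\mu$ near zero. We prove that $\mu$ has a logarithmic spike exactly when $d\le3$, and that in this case $\mu(-\varepsilon,\varepsilon)$ is of order $|\log\varepsilon|^{-d/(4-d)}$. For $d\ge5$ we prove that $\mu(-\varepsilon,\varepsilon)=\varepsilon^{1+o(1)}$, that transport at the band centre has the diffusive exponent, and that zero modes are delocalized. The results hold at every density of points, with no small parameter.
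\end{abstract}

\tableofcontents

\section{Introduction}

A random hopping operator is a weighted adjacency operator of a bipartite graph. Its spectrum is symmetric, and states may pile up at the centre of symmetry. On $\Z$, with i.i.d.\ weights whose logarithms have variance $\sigma^2$, the expected spectral measure satisfies
\[
\mu(-\varepsilon,\varepsilon)\sim\frac{\sigma^2}{|\log\varepsilon|^2}.
\]
Dyson \cite{Dy} found this spike for Gamma distributions, and Kotowski and Vir\'ag \cite{KV1} proved it in general. They deduced that the Novikov--Shubin invariant
\[
\alpha=\liminf_{\varepsilon\to0}\frac{\log\big(\mu(-\varepsilon,\varepsilon)-\mu(\{0\})\big)}{\log\varepsilon},
\]
conjectured to be positive for group ring elements in \cite{LL}, can vanish for a lattice in a Lie group.

The proof in \cite{KV1} rests on transfer matrices, and it leaves open what becomes of the spike in higher dimensions. Physicists predict a weaker singularity on planar lattices \cite{Ga,MDH}, and a diffusive metal at the band centre in high dimensions. The smallest eigenvalues of a planar model on a finite domain were treated in \cite{KV2}. We know of no published theorem that gives the order of the singularity of $\mu$ for a short-range model in dimension above one. In this paper we determine how the spike depends on the dimension for an amorphous model.

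Fix $\lambda>0$. Let $\cB$ (black) and $\cW$ (white) be independent Poisson processes of intensity $\lambda$ on the torus $\R^d/L\Z^d$, extended periodically to $\R^d$. An \emph{edge} $e$ is a pair $(w,b)$ of a white and a black point of $\R^d$, taken modulo $L\Z^d$, and $\ell_e=w-b$. With independent standard complex Gaussians $g_e$, define a periodic self-adjoint operator by
\[
\mathbf H(w,b)=\overline{\mathbf H(b,w)}=g_e\,e^{-|\ell_e|^2/2},
\]
all other entries being zero. On periodic functions it acts as a finite matrix $H_L$. Let $\mu_L$ be the expected eigenvalue counting measure of $H_L$ divided by $2\lambda L^d$. We will see that $\mu_L$ has a weak limit $\mu$ as $L\to\infty$. Small $\lambda$ corresponds to strong disorder.

\begin{theorem}\label{th:main}
For every $\lambda>0$ the following hold as $\varepsilon\to0$.
\begin{enumerate}
\item[(a)] If $d\le3$, then
$c\,|\log\varepsilon|^{-d/(4-d)}\le\mu(-\varepsilon,\varepsilon)\le C\,|\log\varepsilon|^{-d/(4-d)}$.
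\item[(b)] If $d=4$, then $\mu(-\varepsilon,\varepsilon)\le\exp(-|\log\varepsilon|^{1/10})$.
\item[(c)] If $d\ge5$, then $\mu(-\varepsilon,\varepsilon)=\varepsilon^{1+o(1)}$.
\end{enumerate}
In particular $\alpha=0$ for $d\le3$ and $\alpha=1$ for $d\ge5$.
\end{theorem}

The same threshold governs transport. Up to a phase, the vector $\psi_x^\eta=\eta(\mathbf H-i\eta)^{-1}\delta_x$ is the wave started at $x$ and averaged over a time $1/\eta$. The averaging selects energies of order $\eta$. Its mean square spread is
\[
\Lambda(\eta)=\lim_{L\to\infty}\frac{\E\sum_x\sum_{x'}|x-x'|^2|\psi_x^\eta(x')|^2}{\E\sum_x\sum_{x'}|\psi_x^\eta(x')|^2},
\]
where $x$ runs over the points in one period cell and $x'$ over all points.

\begin{theorem}\label{th:spread}
As $\eta\to0$, the spread $\Lambda(\eta)$ is of order $|\log\eta|^{d/(4-d)}$ for $d\le3$, and equals $\eta^{-1+o(1)}$ for $d\ge5$.
\end{theorem}

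\begin{theorem}\label{th:modes}
Let $d\ge5$ and $\tau>0$, and let $\Pi$ be the orthogonal projection onto $\ker H_L$. With probability tending to one,
\[
\max_x\Pi(x,x)\le L^{-d+\tau}\dim\ker H_L .
\]
This remains true conditionally on $|\cB|=|\cW|+1$. In that case the unique normalized zero mode satisfies $\|\psi\|_\infty^2\le L^{-d+\tau}$.
\end{theorem}

Recent proofs of delocalization in $d\ge3$ use a large band width \cite{DYYY} or weak disorder \cite{OAI}, and cover intervals of energies. Our theorems concern only the band centre, but they hold at all disorder strengths.

The proofs begin with an exact translation. The mass that $\mu$ puts at scale $e^{-h}$ is the density of unmatched points in an optimal matching of $\cB$ with $\cW$, where an edge costs $|\ell_e|^2$, an unmatched point costs $h$, and all costs carry Gumbel noise. This suggests the answer. A ball of radius $R$ has a colour imbalance of order $R^{d/2}$, which creates a potential of order $R^{2-d/2}$. Points stay unmatched once the potential reaches $h$. For $d\le3$ this happens at $R\approx h^{2/(4-d)}$ and gives density $R^{-d/2}$. For $d\ge5$ the potential does not grow.

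The main work is a mean value inequality for the potential. We prove it by changing the local densities in two ways that have the same law: by moving points, and by inserting and deleting them. The first measures the flux of the matching and the second measures its potential. Concentration then relates the two.

Several ideas come from earlier work. A heuristic link between chiral hopping at strong disorder and optimal matchings appears in \cite{MDH}. The forest formula of Section~\ref{sec:forest} resembles the spanning tree representation of the sigma model in \cite{DSZ}. The electrostatic picture of quadratic matching goes back to \cite{AKT,CLPS} and was developed rigorously in \cite{GHO,GH}. Dimension four is also critical for the variance of the matching cost \cite{FM,Fe}. An exact symmetry of the disorder is combined with concentration in the study of minimal surfaces in \cite{DEHP}.

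Our argument needs the complex Gaussian weights, the Gaussian profile and the Poisson positions. It does not settle the predictions for lattices, where the colour imbalance is absent. It also does not determine $\alpha$ for $d=4$, or show that $\mu$ has a bounded density for $d\ge5$.

Section~\ref{sec:matching} passes from the operator to the matching problem. Section~\ref{sec:prices} proves the mean value inequality. Theorem~\ref{th:main} is deduced in Section~\ref{sec:zero}, and the other two theorems in Section~\ref{sec:transport}. Constants $c,C$ depend only on $d$ and $\lambda$.

\section{The matching problem and its limit}\label{sec:matching}

\subsection{Gaussian determinants and forests}\label{sec:forest}

In this subsection $\cB,\cW$ are fixed finite sets. Let $K$ be a $\cW\times\cB$ matrix of independent centred complex Gaussians with variances $s_{wb}>0$. Put $H=\left(\begin{smallmatrix}0&K^*\\K&0\end{smallmatrix}\right)$ and $\eta=e^{-h}$.

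Attach to all edges and vertices independent Gumbel variables, $\Pp(G\le x)=\exp(-e^{-x})$, and set
\[
\omega_{wb}=\log s_{wb}+G_{wb},\qquad \omega_v=-h+G_v .
\]
The unmatched vertices of a matching are its \emph{monomers}. The weight of a matching is the sum of $\omega$ over its edges and monomers, and $F$ is the maximal weight.

Call $y:\cB\cup\cW\to\R$ a system of \emph{prices} if $y_v\ge\omega_v$ and $y_w+y_b\ge\omega_{wb}$. By linear programming duality, $F$ is the minimum of $\sum y_v$ over all prices. Prices and a matching are both optimal if and only if equality holds on the edges and monomers of the matching.

\begin{proposition}\label{pr:identity}
Given $K$, let $\psi$ be a centred complex Gaussian vector with covariance $\eta^2(\eta^2+K^*K)^{-1}$.
\begin{enumerate}
\item[(i)] The expected number of black monomers of the optimal matching is $\E\Tr\eta^2(\eta^2+K^*K)^{-1}$.
\item[(ii)] $\E F=\frac12\E\log\det(\eta^2+H^2)+\gamma(|\cB|+|\cW|)$, where $\gamma=\E G$.
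\item[(iii)] There are optimal prices $y$ such that $(e^{-h-y_b})_{b\in\cB}$ has the law of $(|\psi_b|^2)_{b\in\cB}$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{forest} $T$ consists of a set of roots in $\cB$, a set of used white vertices, and an unordered pair $\{i,j\}\subset\cB\cup\{0\}$ for each used vertex. We require these pairs to form a forest on $\cB\cup\{0\}$ in which each component contains exactly one element of $\{\text{roots}\}\cup\{0\}$. For $t\in\R^\cB$ put
\[
x_b=e^{t_b},\quad a_{wb}=s_{wb}x_b/\eta^2,\quad a_{w0}=1,\quad S_w=\sum_ia_{wi},\quad p_{wi}=a_{wi}/S_w,
\]
and define
\[
\pi(T,t)=\prod_be^{-x_b}\prod_{b\text{ root}}x_b\prod_{w\text{ used}}p_{wi}p_{wj}\prod_{w\text{ unused}}p_{w0}.
\]

\emph{The Gaussian side.} Given $K$, the density of $\psi$ is
\[
\pi^{-|\cB|}\det(1+K^*K/\eta^2)\exp(-|\psi|^2-|K\psi|^2/\eta^2).
\]
Fix $\psi$, with $|\psi_b|^2=x_b$, and consider the rows $Y_w=(K_{wb}\psi_b/\eta)_b$. The factor $\exp(-|\sum_bY_{wb}|^2)$ has mean $1/S_w=p_{w0}$. Weighting by it makes $Y_w$ Gaussian with covariance
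\[
\operatorname{diag}(a_w)-a_wa_w^T/S_w=S_w\sum_{\{i,j\}}p_{wi}p_{wj}(e_i-e_j)(e_i-e_j)^T,\qquad e_0=0 .
\]
Expand $\prod_b x_b\cdot\det(1+K^*K/\eta^2)=\det(\operatorname{diag}(x)+\sum_wY_w^*Y_w)$ by the Cauchy--Binet formula. The mean of each term is linear in the covariance of each row that it contains. A determinant of vectors $e_b$ and $e_i-e_j$ is $\pm1$ if they form a forest and $0$ otherwise. Hence $t=(\log|\psi_b|^2)_b$ has density $\sum_T\pi(T,t)$. The terms in which $b$ is a root give the $(b,b)$ cofactor, so
\begin{equation}\label{eq:mass}
\sum_T\int\pi(T,t)\,dt=1,\qquad
\sum_{T:\,b\text{ root}}\int\pi(T,t)\,dt=\E\,\eta^2(\eta^2+K^*K)^{-1}_{bb}.
\end{equation}

\emph{The matching side.} Put $y_b=-h-t_b$. Let $y_w$ be the maximum of the numbers $\omega_{wb}-y_b$, indexed by $b$, and $\omega_w$, indexed by $0$. Say that $(T,t)$ is \emph{realized} if:
\begin{itemize}
\item $y_b\ge\omega_b$, with equality exactly at the roots;
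\item the maximum defining $y_w$ is attained exactly at $0$ if $w$ is unused, and exactly at the pair of $w$ if $w$ is used.
\end{itemize}
In this case match each used $w$ to the end $b$ of its pair $\{b,i\}$ that is farther from the root or from $0$. The matching and the prices $y$ are then optimal, and the black monomers are the roots. Any other optimal prices $y'$ agree with $y$ at the roots. They satisfy $y'_b-y_b\le y'_i-y_i$, where the right side is read as zero for $i=0$. So $y'\le y$ on $\cB$. It follows that at most one pair $(T,t)$ is realized.

For fixed $T$, the equalities determine $t$ from the Gumbel variables of the roots and the matched edges, by a triangular substitution with unit Jacobian. A root contributes the density $x_be^{-x_b}$, and any other black vertex contributes the probability $e^{-x_b}$. At a white vertex we compare the variables $\log a_{wi}+G$. Index $0$ wins with probability $p_{w0}$, and a tie of $i$ and $j$ for first place has density
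\[
\int a_{wi}a_{wj}e^{-2z}\exp(-S_we^{-z})\,dz=p_{wi}p_{wj}.
\]
Thus the realized pair has law $\pi(T,t)\,dt$. By \eqref{eq:mass} it exists almost surely, and (i) and (iii) follow.

By (i) for both colours, the two sides of (ii) have the same derivative in $h$. Their difference tends to zero as $h\to-\infty$.
\end{proof}

\subsection{The expected spectral measure}

Given the points, $H_L$ has the form above, with $s_{wb}=\sum_ee^{-|\ell_e|^2}$ summed over the parallel edges between $w$ and $b$ on the torus. The maximum of $G_e-|\ell_e|^2$ over these edges has the law of $\log s_{wb}+G$. We may therefore keep all edges, with weights $\omega_e=G_e-|\ell_e|^2$. By Proposition~\ref{pr:identity},
\begin{align*}
f_L(h)&:=\frac{\E F}{2\lambda L^d}=\frac12\int\log(\eta^2+x^2)\,d\mu_L+\gamma,\\
N_L(h)&:=-f_L'(h)=\int\frac{\eta^2}{\eta^2+x^2}\,d\mu_L=\frac{\E\,\#\{\text{monomers}\}}{2\lambda L^d}.
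\end{align*}

\begin{lemma}\label{lm:limit}
The measures $\mu_L$ converge weakly to a measure $\mu$. If $f$ and $N$ are given by the same integrals against $\mu$, then for $h\ge2$ and $L\ge 1$,
\[
N_L(h+1)-Ch^{d+2}/L\le N(h)\le N_L(h-1)+Ch^{d+2}/L .
\]
\end{lemma}

\begin{proof}
Deleting a set of edges lowers $F$ by at most $\sum(\omega_e-\omega_w-\omega_b)_+$. For the edges crossing the boundary of a cube of side $L$, and $h\ge1$, this sum has mean at most $Ch^{d+2}L^{d-1}$. Cut the torus of side $L$ open into a cube. Cut a torus of side $L'>L$ into such cubes and a remainder of relative volume $O(L/L')$. This gives
\[
|f_L-f_{L'}|\le Ch^{d+2}(1/L+L/L').
\]
So $f_L$ converges, with error at most $Ch^{d+2}/L$. The $\mu_L$ are symmetric and have bounded second moments, so this determines their limit. The last claim follows because $N=-f'$ and $N_L=-f_L'$ are decreasing.
\end{proof}

\section{Prices and the mean value inequality}\label{sec:prices}

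\subsection{The good event and the envelopes}

Let $\theta\le1/4$ be a small constant depending only on $d$, to be fixed in Lemma~\ref{lm:sep}, and let $\kappa=\theta/(10d)$. We take $h$ large and
\[
L=h^{20}\ \ (d\le3),\qquad L=\exp(2h^{1/10})\ \ (d=4),\qquad L=e^{\kappa h}\ \ (d\ge5).
\]
An edge is \emph{short} if $|\ell_e|\le2\sqrt h$. A vertex is \emph{noisy} if its own Gumbel variable, or that of one of its short edges, exceeds $h^{7/8}$. Otherwise it is \emph{quiet}. Divide the torus into equal cubic cells of side between $h^{3/8}$ and $2h^{3/8}$. Let $\cG$ be the event that:
\begin{enumerate}
\item[(G1)] the Gumbel variables of all vertices and short edges lie in $[-2\log h,\theta h]$, and all other edges have $\omega_e\le-3h$;
\item[(G2)] each cell $Q$ contains $\lambda|Q|(1\pm h^{-1/8})$ points of each colour;
\item[(G3)] each cell contains at most $h^{1/4}$ noisy vertices.
\end{enumerate}
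A union bound shows that (G1) fails with probability at most $CL^dh^{d/2}e^{-\theta h}$. In a given cell, (G2) fails with probability at most $C\exp(-ch^{3d/8-1/4})$. Given (G2), a failure of (G3) in a cell needs $h^{1/4}/2$ out of $h^C$ variables to exceed $h^{7/8}$, which has probability at most $\exp(-h^{9/8}/3)$. Hence $\Pp(\cG^c)\le L^{-8d}$.

In this section $F$ denotes the optimum after all Gumbel variables are truncated to $[-2\log h,\theta h]$. Adding or removing a vertex changes this $F$ by at most $2h$. On $\cG$ the truncation changes neither the optimal matching nor the optimal prices, since long edges have $\omega_e<\omega_w+\omega_b$ in both problems.

On $\cG$ all matched edges are short, and any optimal prices satisfy $-h-2\log h\le y_v\le2h$. The exceptional events below do not depend on the choice of optimal prices. Define the periodic \emph{envelopes}
\[
U(x)=\max\Big(-h,\ \max_b\,(-|x-b|^2-y_b)\Big),\qquad
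V(x)=\max\Big(-h,\ \max_w\,(-|x-w|^2-y_w)\Big).
\]
They take values in $[-h,h+2\log h]$. Since $U(x)+|x|^2$ is convex, $U$ is $4\sqrt h$-Lipschitz, and so is $V$. Feasibility and complementary slackness give
\begin{equation}\label{eq:env}
U(b)\ge-y_b,\qquad y_w\ge U(w)-2\log h,\qquad y_w\le U(w)+h^{7/8}\ \text{ for quiet }w .
\end{equation}
The same holds with the colours, and $U$ and $V$, exchanged.

Fix a smooth radial probability density $\rho$ that is positive exactly on $\{1/2<|x|<1\}$, and let $\rho_r(x)=r^{-d}\rho(x/r)$. For $r\ge\sqrt h$, summing over cells gives, on $\cG$,
\begin{equation}\label{eq:quad}
\sum_w\rho_r(w-x)\,y_w=\lambda\,U*\rho_r(x)+O(h^{7/8}),\qquad
\sum_b\rho_r(b-x)\,y_b=\lambda\,V*\rho_r(x)+O(h^{7/8}).
\end{equation}
Indeed, the envelopes vary by $O(h^{7/8})$ in a cell. The counting errors and the noisy vertices affect a fraction $O(h^{-1/8})$ of the points.

\begin{lemma}\label{lm:sum}
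On $\cG$ we have $U+V\ge-Ch^{7/8}$. For $\sqrt h\le r\le L/40$ we also have
\[
(U+V)*\rho_r\le C(h^{7/8}+h^{3/2}/r).
\]
\end{lemma}

\begin{proof}
At a quiet black point, $U+V\ge-h^{7/8}$ by \eqref{eq:env}. Every cell contains such a point, so the first bound follows from the Lipschitz property.

For the second, add the two sums in \eqref{eq:quad}. Monomers contribute negative terms. A matched edge contributes at most
\[
\rho_r(w-x)G_e+|\rho_r(b-x)-\rho_r(w-x)|\,|y_b| .
\]
The first terms add up to at most $Ch^{7/8}$. The second are $O(h^{3/2}r^{-d-1})$, and $O(r^d)$ of them are nonzero.
\end{proof}

\subsection{Moving the points}

The \emph{outside} of a ball consists of the points outside it, their Gumbel variables, and those of the edges between them.

\begin{lemma}\label{lm:conc}
Suppose that a function $\Psi$ of the configuration changes by $O(h)$ when a vertex in a given ball of radius $r\ge1$ is added or removed. Then $D=\Psi-\E[\Psi\mid\text{outside}]$ satisfies
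\[
\|D\|_2\le Chr^{d/2},\qquad \Pp\big(|D|>Ch\sqrt{pr^d}\big)\le Ce^{-p}\quad(1\le p\le r^d).
\]
\end{lemma}

\begin{proof}
Condition on the two numbers of points in the ball. Expose these vertices one at a time, each with its edges to the outside and to the earlier vertices. The martingale increments are $O(h)$, so Azuma's inequality applies. The conditional mean is $O(h)$-Lipschitz in the two numbers, which have Poisson tails.
\end{proof}

For a function $\varphi$ let $\xi(\varphi)=\sum_w\varphi(w)-\sum_b\varphi(b)$, and let $\nu(\varphi)$ be the same sum restricted to monomers.

Suppose that $\varphi$ is smooth and $|\Delta\varphi|\le1$. Delete each white point with probability $(\Delta\varphi)_-$, and insert new white points with intensity $\lambda(\Delta\varphi)_+$. Do the same for black points, with $-\varphi$ in place of $\varphi$. Let $F^\varphi$ be the conditional expectation of the new optimum given the original configuration.

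\begin{lemma}\label{lm:move}
Let $\sqrt h\le r\le r'\le L/40$, with $r'\le4r$ if $d\le4$, and let $0<a\le cr^2$. Let $\varphi$ be supported in $B(x_0,r')$ and satisfy
\[
|\nabla^j\varphi(x)|\le Car^{-j}(1+|x-x_0|/r)^{2-d-j},\qquad j=1,2,3 .
\]
There is a variable $D$, obeying the bounds of Lemma~\ref{lm:conc} with radius $r'$, such that on $\cG$
\[
4(\xi-\nu)(\varphi)\le F^\varphi-F+D+Car^{d-2}(a+h^{3/2}/r).
\]
\end{lemma}

\begin{proof}
Move each black point $b$ to $b+\nabla\varphi(b)$ and each white point $w$ to $w-\nabla\varphi(w)$, keeping all Gumbel variables. For small $c$ both maps are diffeomorphisms of the ball. Let $F'$ be the optimum after the move.

With $u_e=\nabla\varphi(w)+\nabla\varphi(b)$, the weight of an edge changes by $2\ell_e\cdot u_e-|u_e|^2$. By the trapezoid rule,
\[
\ell_e\cdot u_e=2(\varphi(w)-\varphi(b))+O(|\ell_e|^3\sup\nolimits_{[b,w]}|\nabla^3\varphi|).
\]
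Use the old optimal matching in the new configuration. The sum of $\varphi(w)-\varphi(b)$ over its edges is $(\xi-\nu)(\varphi)$. By (G2) and the bounds on $\varphi$,
\[
F'\ge F+4(\xi-\nu)(\varphi)-Ca^2r^{d-2}-Ch^{3/2}ar^{d-3}.
\]

The moved points form Poisson processes. By the change of variables formula, their intensities differ from $\lambda(1-\Delta\varphi)$ and $\lambda(1+\Delta\varphi)$ by $O(a^2r^{d-4})$ in $L^1$. The latter are the intensities after deletion and insertion, and neither operation affects the outside. Coupling the two laws gives
\[
\big|\E[F'-F^\varphi\mid\text{outside}]\big|\le Cha^2r^{d-4}\le Ca^2r^{d-2}.
\]
Apply Lemma~\ref{lm:conc} to $\Psi=F'-F^\varphi$.
\end{proof}

\subsection{The mean value inequality}

Let $M$ be a large constant, and put $q=U-V$. A \emph{step} is a pair of powers of four with $M\sqrt h\le r<r'\le L/40$, such that $r'=4r$ if $d\le4$, and $r'\le r^{11/10}$ if $d\ge5$. Set
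\[
z(r)=r^{2-d/2}/h,\quad p=1/z(r)\quad(d\le3),\qquad\quad z(r)=h^{-1/2},\quad p=h^{9/8}\quad(d\ge4).
\]

\begin{lemma}\label{lm:step}
Fix $x$ and a step with $z=z(r)\le1$. Outside an event of probability $Ce^{-p}$, the following holds on $\cG$. If $B(x,r')$ contains no white monomer, then
\[
q*\rho_r(x)\le q*\rho_{r'}(x)+C(z^{1/4}h+h^{7/8}+h^{3/2}/r).
\]
\end{lemma}

\begin{proof}
Take $x=0$, $a=z^{1/4}h$ and $m=ar^{d-2}$. Let $\varphi$ be the radial function that vanishes outside $B(0,r')$ and solves $-\Delta\varphi=m(\rho_r-\rho_{r'})$. It satisfies the hypotheses of Lemma~\ref{lm:move}, and $0\le\varphi\le Ca$. Since there are no white monomers in its support, $\nu(\varphi)\le0$.

We bound $F^\varphi$ by duality. In the inner annulus white points are deleted and black points are inserted. In the outer annulus the opposite happens. Keep the prices of the surviving points, and give each new point the least price compatible with its own weight and with the original points. Two new points of opposite colours are at distance at least $r>2\sqrt h$, so the edges between them impose no further constraint.

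The price of a new white point at $x'$ is at most $U(x')$ plus the positive part of the maximum of $O(h^{d/2})$ Gumbel variables. Its mean is therefore at most $U(x')+C\log h$. The same holds for black points with $V$. Together with \eqref{eq:quad}, this gives
\[
F^\varphi-F\le\lambda m\big(q*\rho_{r'}(0)-q*\rho_r(0)\big)+Cmh^{7/8}.
\]
By Lemma~\ref{lm:move},
\[
\lambda\big(q*\rho_r(0)-q*\rho_{r'}(0)\big)\le\frac{D-4\xi(\varphi)}m+C(a+h^{7/8}+h^{3/2}/r).
\]
Lemma~\ref{lm:conc} applies to $\xi(\varphi)$ too, because $\varphi\le Ch$, and $p\le r^d$ in all cases. So outside an event of probability $Ce^{-p}$ the fraction is at most
\[
C\sqrt p\;z^{-1/4}\,(r')^{d/2}r^{2-d}.
\]
For $d\le3$ this is $O(z^{1/4}h)$. For $d\ge4$ we have $(r')^{d/2}\le Cr^{d-2}$, so it is $O(h^{11/16})$.
\end{proof}

This estimate is useless at the scale $\sqrt h$ of the longest edges. There we use convexity instead.

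\begin{lemma}\label{lm:small}
Fix $M$ and $\tau>0$. For large $h$ the following holds on $\cG$, for all $x$ and all $r\in[\sqrt h/(80d),4M\sqrt h]$. If $B(x,2r)$ contains no white monomer, then $U(x)\le U*\rho_r(x)+\tau h$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $h\to\infty$, with $x=0$. Passing to a subsequence, we may assume that $r/\sqrt h\to r_*>0$ and that $U(\sqrt h\,\cdot)/h\to u$ locally uniformly. Then $\Phi=u+|\cdot|^2$ is convex, and $u(0)\ge u*\rho_{r_*}(0)+\tau$.

Consider the matched pairs $(w,b)$ with $w\in B(0,2r)$ quiet. Rescale them by $\sqrt h$ and give each the mass $\lambda^{-1}h^{-d/2}$. Along a further subsequence these measures converge to a measure $\pi$. By (G2) and (G3), the first marginal of $\pi$ is Lebesgue measure on $B(0,2r_*)$, and the second is at most Lebesgue measure.

For each such pair, \eqref{eq:env} gives $U(w)\le-|w-b|^2-y_b+Ch^{7/8}$. Hence for every $x'$,
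\[
U(x')+|x'|^2\ge U(w)+|w|^2+2b\cdot(x'-w)-Ch^{7/8}.
\]
So $\pi$ is supported on $\{(w,b):2b\in\partial\Phi(w)\}$. Consequently $|\partial\Phi(E)|\ge2^d|E|$ for every closed ball $E\subset B(0,2r_*)$.

We use two standard facts about a convex function \cite{Mc}. At almost every point it has a Hessian in the sense of Alexandrov, whose determinant is the limit of $|\partial\Phi(E)|/|E|$ over small balls around the point. Also, the distributional Laplacian is at least the trace of this Hessian. The inequality of arithmetic and geometric means now gives $\Delta\Phi\ge2d$. Thus $u$ is subharmonic in $B(0,2r_*)$, a contradiction.
\end{proof}

\begin{proposition}\label{pr:mean}
For every $\tau>0$ there are $M$ and $\delta>0$ such that the following holds for large $h$. Let $R\le L/40$ be a power of four. If $d\le3$, assume $z(R)\le\delta$ and let $\Omega$ be a fixed ball of radius $100R$. If $d\ge4$, let $\Omega$ be the torus. On $\cG$, outside an exceptional event,
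\begin{equation}\label{eq:mean}
U(x)\le U*\rho_r(x)+\tau h
\end{equation}
for all $x\in\Omega$ and all powers of four $r\in[\sqrt h/(80d),R]$ such that $B(x,2r)$ contains no white monomer. The same holds for $V$ and black monomers.

The exceptional event has probability at most $Ce^{-c/z(R)}$ if $d\le3$, and at most $L^{-8d}$ if $d\ge4$. It is empty if $R\le4M\sqrt h$.
\end{proposition}

\begin{proof}
For each step $(r,r')$ with $r'\le R$, apply Lemma~\ref{lm:step} at the points of a net in $\Omega$ of mesh $z(r)^{1/4}r$. The functions $q*\rho_r$ and $q*\rho_{r'}$ are $(Ch/r)$-Lipschitz. So the conclusion of the lemma extends to all $x\in\Omega$ such that $B(x,2r')$ has no white monomer.

For $d\le3$ the net has at most $Cz(r)^{-C}$ points. As $z(r)$ is geometric in the scale, the total failure probability is at most
\[
\sum_{r<R}Cz(r)^{-C}e^{-1/z(r)}\le Ce^{-c/z(R)}.
\]
For $d\ge4$ it is at most $Ch^2L^d\exp(-h^{9/8})$.

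Let $r_0$ be the least power of four with $r_0\ge M\sqrt h$. For $r\le r_0$, use Lemma~\ref{lm:small}. For $r>r_0$, join $r_0$ to $r$ by a chain of $J$ steps. We can take $J=O(\log h)$ if $d\ne4$, and $J=O(h^{1/10})$ if $d=4$. In all cases $Jh^{7/8}=o(h)$. Adding the estimates gives
\[
q*\rho_{r_0}(x)\le q*\rho_r(x)+C(\delta^{1/4}+1/M)h+o(h).
\]
Since $2U=q+(U+V)$, Lemma~\ref{lm:sum} gives the same inequality with $U$ in place of $q$. Choose $\delta$ small and $M$ large, and apply Lemma~\ref{lm:small} at radius $r_0$ with $\tau/2$.
\end{proof}

\subsection{Separation of monomers}

A black monomer forces $U$ to be nearly maximal, and \eqref{eq:mean} spreads this to its surroundings. This keeps white monomers away.

\begin{lemma}\label{lm:sep}
Let $\theta$ be small enough, take $M,\delta$ from Proposition~\ref{pr:mean} with $\tau=\theta$, and let $h$ be large.
\begin{enumerate}
\item[(a)] If $d\ge4$, then with probability at least $1-2L^{-8d}$ all monomers have the same colour.
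\item[(b)] Let $d\le3$. On $\cG$, no ball of radius $M\sqrt h$ contains monomers of both colours. If $R$ is a power of four with $z(R)\le\delta$, the probability that $\cG$ holds and a given ball of radius $R$ contains monomers of both colours is at most $Ce^{-c/z(R)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We assume $\cG$ and \eqref{eq:mean}, and derive a contradiction from two monomers of opposite colours at distance $s_0$.

Start at one of them, and jump repeatedly to the nearest monomer of the other colour. Stop when a jump is at least $0.9$ times as long as the previous one. This produces monomers $b,w$ at distance $s\le s_0$, within $10s_0$ of the start, such that neither has a monomer of the other colour at distance less than $0.9s$. Since
\[
-s^2-2\log h\le y_b+y_w\le-2h+2\theta h,
\]
we have $s\ge\sqrt h$. Choose a power of four $r\in(s/(80d),s/(20d)]$, and let $n=\lfloor0.8s/r\rfloor$. Then $16\le n\le64d$ and $nr\ge0.75s$. All centres and radii used below lie in the range of Proposition~\ref{pr:mean}, in both (a) and (b).

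The functions $\hat U=h+2\log h-U$ and $\hat V=h+2\log h-V$ are nonnegative. By \eqref{eq:env}, $\hat U(b)$ and $\hat V(w)$ are at most $2\theta h$. As $(n+1)r<0.9s$, we may iterate \eqref{eq:mean} $n$ times and obtain
\[
\hat U*\rho_r^{*n}(b)\le(n+2)\theta h,\qquad \hat V*\rho_r^{*n}(w)\le(n+2)\theta h .
\]
The density $\rho_r^{*n}$ is positive on $B(0,nr)$. So on the ball of radius $r$ around the midpoint of $b$ and $w$, both kernels are at least $c_dr^{-d}$. Some point $x$ therefore has $\hat U(x)+\hat V(x)\le C_d\theta h$, where $C_d$ depends only on $d$.

Fix $\theta\le1/(4C_d)$. The maxima defining $U(x)$ and $V(x)$ are attained at points $b'$ and $w'$. These satisfy $|x-b'|^2\le\hat U(x)$ and $|x-w'|^2\le\hat V(x)$. Hence
\[
-2C_d\theta h-2\log h\le y_{b'}+y_{w'}\le-U(x)-V(x)\le-2h+C_d\theta h,
\]
which is impossible.
\end{proof}

\section{The expected spectral measure at zero}\label{sec:zero}

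For $\eta=e^{-h}$ we have
\begin{equation}\label{eq:convert}
\tfrac12\mu(-\eta,\eta)\le N(h)\le\mu(-\varepsilon,\varepsilon)+\int_{|x|\ge\varepsilon}\frac{\eta^2}{x^2}\,d\mu .
\end{equation}
So it suffices to estimate the monomer density $N(h)$.

\subsection{Dimensions one, two and three}

Let $\chi$ be smooth and supported in $B(0,1)$, with $0\le\chi\le1$ and $\chi=1$ on $B(0,1/2)$. Put $\chi_r=\chi(\cdot/r)$. Apply Lemma~\ref{lm:move} to $\varphi=\pm a\chi_r$, with $r'=r$ and $h\le a\le cr^2$. On $\cG$ the expected number of inserted and deleted points is $O(ar^{d-2})$, so $F^\varphi-F\le Char^{d-2}$. Dividing by $a$ gives
\begin{equation}\label{eq:flux}
\big\|(\xi-\nu)(\chi_r)\mathbf 1_\cG\big\|_2\le C\big(ar^{d-2}+hr^{d/2}/a\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:main}(a)]
\emph{Lower bound.} For a large constant $A$, choose $a=Ah$ and $r^{2-d/2}=A^2h$. The right side of \eqref{eq:flux} is then at most $Cr^{d/2}/A$. By the central limit theorem, $\E|\xi(\chi_r)|\mathbf 1_\cG\ge cr^{d/2}$. So for large $A$ the ball $B(0,r)$ contains on average at least $cr^{d/2}/2$ monomers. By stationarity,
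\[
N_L(h)\ge cr^{-d/2}\ge c'h^{-d/(4-d)}.
\]

\emph{Upper bound.} Let $R$ be the largest power of four with $z(R)\le\delta$, so that $R$ is of order $h^{2/(4-d)}$. For a monomer $v$, let $r(v)$ be the largest power of four $r\le R$ such that $B(v,2r)$ contains no monomer of the other colour. On $\cG$ we have $r(v)\ge M\sqrt h/16$. Taking $M$ large, we may use \eqref{eq:flux} with $a=h$ at all these radii. For $r\le R$ we have $r^{d/2}\le hr^{d-2}$, so
\[
\|\nu(\chi_r)\mathbf 1_\cG\|_2\le Chr^{d-2}.
\]

Suppose that $r(v)=r$ and $|x-v|<r/2$. Then all monomers in $B(x,r)$ have the same colour. The number of monomers in $B(x,r/2)$ is therefore at most $|\nu(\chi_r(\cdot-x))|$. If $r<R$, then moreover $B(x,16r)$ contains both colours.

Integrate over $x$, and use the Cauchy--Schwarz inequality with Lemma~\ref{lm:sep}(b). When $16r>R$, bound the probability by one. The expected density of monomers with $r(v)=r$, on $\cG$, is then at most $Cr^{-d}\cdot hr^{d-2}e^{-c/z(r)}$. Hence
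\[
N_L(h)\le C\sum_{r\le R}hr^{-2}e^{-c/z(r)}+C\,\Pp(\cG^c)^{1/2}\le ChR^{-2}\le Ch^{-d/(4-d)}.
\]

Since $L=h^{20}$, Lemma~\ref{lm:limit} transfers both bounds to $N(h)$. Now use \eqref{eq:convert}, with $\eta=\varepsilon$ for the upper bound and $\eta=\varepsilon^2$ for the lower bound.
\end{proof}

\subsection{Dimension four and higher}

\begin{proof}[Proof of Theorem~\ref{th:main}(b)]
When all monomers have the same colour, their number is $\big||\cB|-|\cW|\big|$. By Lemma~\ref{lm:sep}(a), $N_L(h)\le CL^{-2}$. Lemma~\ref{lm:limit} gives $N(h+1)\le Ch^6\exp(-2h^{1/10})$, and \eqref{eq:convert} applies.
\end{proof}

For the rest of this section $d\ge5$. A bar denotes the average over the torus.

\begin{lemma}\label{lm:flat}
Let $\tau>0$ and let $h$ be large. With probability at least $1-3L^{-8d}$ the following hold: $\cG$ occurs, all monomers have the same colour, and $\overline U+\overline V\le\tau h$. Moreover, $\max U\le\overline U+\tau h$ if there is no white monomer, and $\max V\le\overline V+\tau h$ if there is no black monomer.
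\end{lemma}

\begin{proof}
Let $r$ be the largest power of four with $r\le L/40$. The bound on $\overline U+\overline V$ follows from Lemma~\ref{lm:sum}. If there is no white monomer, Proposition~\ref{pr:mean} with a parameter $\tau'$ gives $U\le U*\rho_r+\tau'h$ everywhere. Since $r/L\in[1/160,1/40]$, the density $\rho_r^{*n}$ on the torus is within total variation distance $Ce^{-cn}$ of uniform. So
\[
U\le\overline U+Ce^{-cn}h+n\tau'h .
\]
Choose first $n$ and then $\tau'$. The argument for $V$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(c)]
\emph{Upper bound.} Let $k=\kappa h/2$, so that $L=e^{2k}$. We use the prices for the penalty $h$ to count the monomers for the smaller penalty $k$. Write $F_k$ for the untruncated optimum with penalty $k$ and the same Gumbel variables.

Condition on $\mathcal E=\{|\cB|=|\cW|\}$, which has probability at least $cL^{-d/2}$. On the event of Lemma~\ref{lm:flat} the optimal matching for $h$ is then perfect, and $\max U+\max V\le3\tau h$. By \eqref{eq:env}, $y_b\ge-\max U$ and $y_w\ge-\max V$. Add a constant to all black prices and subtract it from all white prices, so that the resulting numbers $y'_v$ are all at least $-2\tau h$. They still satisfy the edge constraints, and their sum is the weight of a perfect matching. Therefore
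\[
F_k\ge\sum_vy'_v,\qquad F_{k-1}\le\sum_v\max(y'_v,\,1-k+G_v).
\]
The number of monomers for the penalty $k$ is at most
\[
F_{k-1}-F_k\le\sum_v(G_v+1-k+2\tau h)_+ .
\]
Now $\E(G-x)_+\le e^{-x}$, and the exceptional event has conditional probability at most $L^{-7d}$. So the expected number of these monomers given $\mathcal E$ is at most $CL^de^{-k+2\tau h}$.

By eigenvalue interlacing, adding a vertex changes $\Tr\eta^2(\eta^2+H_L^2)^{-1}$ by $O(1)$. With or without conditioning on $\mathcal E$, the numbers of points differ from $\lambda L^d$ by $O(L^{d/2})$ in mean. By Proposition~\ref{pr:identity}(i), removing the conditioning thus changes the expected number of monomers by $O(L^{d/2})$. As $\tau$ is arbitrary, Lemma~\ref{lm:limit} gives
\begin{equation}\label{eq:upper}
N(k)\le e^{-k+o(k)}.
\end{equation}

\emph{Lower bound.} Let $\mathsf f(\lambda,h)=2\lambda f(h)$ be the limiting optimum per unit volume. By \eqref{eq:upper} it is bounded for $h\ge1$. The optimal matching satisfies
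\[
F+\tfrac12\sum_{e\text{ matched}}|\ell_e|^2\le\sum_e(G_e-|\ell_e|^2/2)_++\sum_v(G_v-h)_+ .
\]
So $\sum|\ell_e|^2$ has mean $O(L^d)$ as $L\to\infty$, uniformly in $h\ge1$. Dilate the configuration by $(1-\sigma)^{-1/d}$ and keep its matching. This gives
\[
\mathsf f(\lambda(1-\sigma),h)\ge\mathsf f(\lambda,h)-C\sigma\qquad(0<\sigma\le1/2).
\]

The variable $G+1$ has the law of $\max(G,G'+\log(e-1))$, with $G'$ an independent copy of $G$. Represent the vertex weights for the penalty $h-1$ in this way. Leave unmatched the vertices with $G'\ge h+A$, each of which earns at least $A$, and optimize the others with penalty $h$. With $\sigma=\Pp(G\ge h+A)$ we obtain
\[
2\lambda N(h-1)\ge\mathsf f(\lambda,h-1)-\mathsf f(\lambda,h)\ge(2\lambda A-C)\sigma .
\]
Taking $A$ to be a large constant yields
\begin{equation}\label{eq:lower}
N(h)\ge ce^{-h}.
\end{equation}

By \eqref{eq:upper} and \eqref{eq:convert}, $\mu(-\varepsilon,\varepsilon)\le\varepsilon^{1-o(1)}$. The integral in \eqref{eq:convert} is then at most $\eta^2\varepsilon^{-1-o(1)}$. Take $\eta=\varepsilon^{1+\tau}$ and use \eqref{eq:lower}. This gives $\mu(-\varepsilon,\varepsilon)\ge c\varepsilon^{1+\tau}$ for every $\tau>0$ and all small $\varepsilon$.
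\end{proof}

\section{Transport and zero modes}\label{sec:transport}

\subsection{The spread of a wave}

Theorem~\ref{th:spread} follows from the estimates on $N$ in Section~\ref{sec:zero} and the next formula, which is a form of the Einstein relation.

\begin{proposition}
For all $d$ and $\eta=e^{-h}$,
\[
\Lambda(\eta)=\frac d2\cdot\frac{1-N(h)}{N(h)}.
\]
\end{proposition}

\begin{proof}
The Bloch fibres of $\mathbf H$ are obtained from $H_L$ by multiplying each $g_e$ by $e^{i\vartheta\cdot\ell_e}$, with $\vartheta\in\R^d$. This does not change the law. By Parseval's identity, the denominator in the definition of $\Lambda$ is $2\lambda L^dN_L(h)$.

For $\zeta\in\mathbb C$, let $K(\zeta)$ be the block $K$ with each $g_e$ multiplied by $e^{\zeta\ell_e^1}$, where $\ell_e^1$ is the first coordinate of $\ell_e$. Let $H(\zeta)$ be the corresponding Hermitian matrix, and put
\[
X=\eta^2\,\E\Tr\big[(\eta^2+K^*K)^{-1}\dot K^*(\eta^2+KK^*)^{-1}\dot K\big],\qquad \dot K=K'(0).
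\]
Multiplying a kernel by $(x-x')_1$ corresponds to differentiating its fibres in $\vartheta_1$. So by Parseval's identity and the resolvent identity, each coordinate contributes $2X$ to the numerator of $\Lambda$.

Let $\Psi(\zeta)=\frac12\E\log\det(\eta^2+H(\zeta)^2)$. Differentiating under the expectation gives $\partial_\zeta\partial_{\bar\zeta}\Psi(0)=X$. The function $\Psi$ depends only on $\beta=\operatorname{Re}\zeta$, so $\Psi''(0)=4X$. For real $\beta$,
\[
e^{-|\ell|^2+2\beta\ell^1}=e^{\beta^2}e^{-|\ell-\beta e_1|^2}.
\]
Translating the white process shows that the spectrum of $H(\beta)$ has the same law as that of $e^{\beta^2/2}H_L$. Hence
\[
\Psi''(0)=\E\Tr H_L^2(\eta^2+H_L^2)^{-1}=2\lambda L^d(1-N_L(h)).
\]
The numerator is therefore $d\lambda L^d(1-N_L(h))$. Let $L\to\infty$.
\end{proof}

\subsection{Delocalization}

\begin{proof}[Proof of Theorem~\ref{th:modes}]
Put $h=\kappa^{-1}\log L$. The pairs $(|\cB|,|\cW|)$ of probability less than $L^{-2d}$ have total probability $O(L^{-d}\log^2L)$. This is negligible even after conditioning on $|\cB|=|\cW|+1$. By symmetry, we may thus condition on a pair $(m,n)$ of probability at least $L^{-2d}$ with $m>n$. Almost surely $\ker H_L=\ker K$, and it has dimension $m-n$.

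The event of Lemma~\ref{lm:flat} has conditional probability at least $1-3L^{-6d}$, and on it there is no white monomer. Summing over cells as in \eqref{eq:quad} gives $\overline V=m^{-1}\sum_by_b+o(h)$. By \eqref{eq:env}, Lemma~\ref{lm:flat} and Jensen's inequality,
\[
\max_b(-y_b)\le\max U\le-\overline V+2\tau h\le\log\Big(\frac1m\sum_be^{-y_b}\Big)+3\tau h .
\]
By Proposition~\ref{pr:identity}(iii), with probability tending to one,
\[
\max_b|\psi_b|^2\le L^{3\tau/\kappa}\,m^{-1}\|\psi\|_2^2 .
\]
By Proposition~\ref{pr:identity}(i), $\E\|\psi\|_2^2$ is the expected number of black monomers, which is $m-n+o(1)$. So with probability tending to one, $\|\psi\|_2^2\le L^\tau(m-n)$.

Finally, the covariance of $\psi$ dominates $\Pi$. At a point $b$ maximizing $\Pi(b,b)$, we therefore have $|\psi_b|^2\ge L^{-\tau}\Pi(b,b)$ with probability tending to one. Since $m\ge cL^d$ and $\tau$ is arbitrary, the three estimates prove the theorem.
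\end{proof}

\begin{thebibliography}{DEHP}
\bibitem[AKT]{AKT} M. Ajtai, J. Koml\'os, G. Tusn\'ady, On optimal matchings, Combinatorica 4 (1984).
\bibitem[CLPS]{CLPS} S. Caracciolo, C. Lucibello, G. Parisi, G. Sicuro, Scaling hypothesis for the Euclidean bipartite matching problem, Phys. Rev. E 90 (2014).
\bibitem[DEHP]{DEHP} B. Dembin, D. Elboim, D. Hadas, R. Peled, Minimal surfaces in random environment, preprint (2024).
\bibitem[DSZ]{DSZ} M. Disertori, T. Spencer, M. Zirnbauer, Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model, Comm. Math. Phys. 300 (2010).
\bibitem[DYYY]{DYYY} S. Dubova, F. Yang, H.-T. Yau, J. Yin, Delocalization of non-mean-field random matrices in dimensions $d\ge3$, preprint (2025).
\bibitem[Dy]{Dy} F. Dyson, The dynamics of a disordered linear chain, Phys. Rev. 92 (1953).
\bibitem[Fe]{Fe} S. Feng, Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher, arXiv:2610.14304.
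\bibitem[FM]{FM} S. Feng, G. Mordant, Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four, arXiv:2609.26597.
\bibitem[Ga]{Ga} R. Gade, Anderson localization for sublattice models, Nucl. Phys. B 398 (1993).
\bibitem[GH]{GH} M. Goldman, M. Huesmann, A fluctuation result for the displacement in the optimal matching problem, arXiv:2105.02915.
\bibitem[GHO]{GHO} M. Goldman, M. Huesmann, F. Otto, A large-scale regularity theory for the Monge--Amp\`ere equation with rough data and application to the optimal matching problem, arXiv:1808.09250.
\bibitem[KV1]{KV1} M. Kotowski, B. Vir\'ag, Dyson's spike for random Schroedinger operators and Novikov--Shubin invariants of groups, arXiv:1602.06626.
\bibitem[KV2]{KV2} M. Kotowski, B. Vir\'ag, Tracy--Widom fluctuations in 2D random Schr\"odinger operators, Comm. Math. Phys. 370 (2019).
\bibitem[LL]{LL} J. Lott, W. L\"uck, $L^2$-topological invariants of 3-manifolds, Invent. Math. 120 (1995).
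\bibitem[Mc]{Mc} R. McCann, A convexity principle for interacting gases, Adv. Math. 128 (1997).
\bibitem[MDH]{MDH} O. Motrunich, K. Damle, D. Huse, Particle-hole symmetric localization in two dimensions, Phys. Rev. B 65 (2002), 064206.
\bibitem[OAI]{OAI} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026), github.com/openai/math.
\end{thebibliography}
\end{document}
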